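# The range of the ordered coinvariants of Cantor minimal $\mathbb Z^d$-systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which ordered groups occur as the zeroth homology of a free minimal action of $\mathbb Z^d$, $d\ge 2$, on the Cantor set. They are exactly the extensions of non-cyclic simple dimension groups by countable abelian torsion groups, with an arbitrary order unit. The same holds for every countable torsion-free amenable group that is not locally cyclic. It follows that every Cantor minimal $\mathbb Z$-system is orbit equivalent to a free $\mathbb Z^d$-system for every $d$. This settles the range problem left open in the classification of Giordano, Matui, Putnam and Skau.

## 1. Introduction

Let a countable group $\Gamma$ act on a compact metrizable zero-dimensional space $X$, and put $H_k(X)=H_k(\Gamma;C(X,\mathbb Z))$. For a free action, this is the homology of the étale orbit equivalence relation. The group
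$$H_0(X)=C(X,\mathbb Z)/\langle f-f\circ g\rangle$$
has a positive cone $H_0(X)^+$, the image of the nonnegative functions, and a unit $[1]$. We ask which triples $(H_0(X),H_0(X)^+,[1])$ come from free minimal Cantor actions.

### Previous results

- For $\Gamma=\mathbb Z$, Herman, Putnam and Skau [HPS] showed that one gets exactly the non-cyclic simple dimension groups with order unit.
- Giordano, Matui, Putnam and Skau [GMPS] proved that $H_0$ modulo infinitesimals classifies minimal Cantor $\mathbb Z^d$-systems up to orbit equivalence. They left its range open for $d>1$ [GMPS, §2]. Putnam [Pu] asks for the range of $H_0$ itself.
- Cortez and Petite [CP] realized by $\mathbb Z^d$-actions the orbit equivalence classes of Toeplitz $\mathbb Z$-subshifts. In these classes the unit is divisible by infinitely many integers. A model for $\mathbb Z^2$-actions with prescribed *first* cohomology is announced in [GPS].
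- Torsion in $H_0$ was found in examples by Gähler, Hunton and Kellendonk [GHK] and by Matui [Ma1].
- Ala, Liao and Tikuisis [ALT] realized $D\oplus E$, for $D$ a non-cyclic simple dimension group and $E\le\mathbb Q/\mathbb Z$. Their examples are étale equivalence relations generated by tail equivalence and a partial homeomorphism, with no acting group prescribed.

### New results

Call $(G,G^+,u)$ **admissible** if $G$ is a countable abelian group and there are a nonempty metrizable Choquet simplex $K$ and a homomorphism $G\to\operatorname{Aff}(K)$, $v\mapsto\hat v$, with dense range, such that
$$\hat u=1,\qquad G^+=\{0\}\cup\{v:\hat v>0\text{ on }K\}.$$
Equivalently [Go, Ch. 14], $G/\operatorname{Tor}G$ is a non-cyclic simple dimension group, an element of $G$ is strictly positive exactly when its image is, and $u>0$. The torsion subgroup is arbitrary and need not be a direct summand.

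**Theorem A.** *Let $\Gamma$ be a countable torsion-free amenable group that is not locally cyclic, for example $\mathbb Z^d$ with $d\ge2$. A triple $(G,G^+,u)$ is isomorphic to $(H_0(X),H_0(X)^+,[1])$ for some free minimal action of $\Gamma$ on a Cantor set $X$ if and only if it is admissible.*

*Moreover, the action can be chosen so that the inclusion of the constants induces isomorphisms $H_k(\Gamma;\mathbb Z)\cong H_k(X)$ for all $k\ge1$.*

Necessity is a known consequence of almost finiteness. The realization is new.

No other countably infinite amenable group realizes all admissible triples. A subgroup of finite order $n$ forces $[1]$ to be divisible by $n$. Coinvariants of $\mathbb Z$-actions are torsion-free, and by taking direct limits so are those of locally cyclic groups.

**Corollary B.** *For every $d\geq 1$, every minimal homeomorphism of the Cantor set is orbit equivalent to a free minimal $\mathbb Z^d$-action. Thus the range of the invariant of [GMPS] consists, for every $d$, of all non-cyclic simple dimension groups with order unit and no nonzero infinitesimals.*

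**Corollary C.** *There is a countable torsion-free amenable group $\Gamma_0$ with the following property. Let $A$ be a unital, simple, separable, nuclear, $\mathcal Z$-stable, stably finite C\*-algebra that satisfies the UCT and has real rank zero and $K_1(A)=0$. Then $A\cong C(X)\rtimes\Gamma_0$ for a free minimal action on a Cantor set $X$.*

Principal groupoid models for stably finite classifiable algebras are constructed in [Li] (with a twist) and [IR] (without). For the algebras in Corollary C, the groupoid can be taken to come from a Cantor action of one fixed group.

### Method

We first build a free, non-minimal system $M$ as an inverse limit of subshifts of finite type. It carries an invariant $G$-valued measure $\mu$. Torsion and divisibility come from a construction with mod $p$ flows, which adjoins a $p$-th root to a class in $H_0$ and creates no other torsion (§4). We then modify the connecting maps locally, preserving $\mu$ and killing its kernel (§6). The new inverse limit is $X$.

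The scheme is modelled on inductive limit constructions for dimension groups and C\*-algebras. Our use of homoclinic pairs and one-endedness is inspired by the cocycle arguments of Livšic, Schmidt [Sc] and Chung–Jiang [CJ]. Proposition 5.4(b) is a group-valued form of Akin's goodness condition [Ak].

## 2. Preliminaries

From now on $\Gamma$ is as in Theorem A. A *system* is a nonempty compact metrizable zero-dimensional $\Gamma$-space. Maps between systems are continuous and equivariant.

Write $\operatorname{Pr}(Z)$ for the Choquet simplex of invariant probability measures on $Z$. By amenability, invariant measures lift along surjective maps. Put $[U]=[1_U]$, and $\|a\|=\sup_{\lambda\in\operatorname{Pr}(Z)}|\lambda(a)|$ for $a\in H_0(Z)$. For finite $W\subset\Gamma$, a set $V\subset Z$ is *$W$-separated* if the sets $gV$, $g\in W$, are pairwise disjoint. "Sufficiently invariant" refers to the left Følner condition.

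**Tiling theorem.** *Every free system has finite partitions $Z=\bigsqcup_j\bigsqcup_{g\in F_j}gV_j$, with the $V_j$ clopen and the finite sets $F_j$ as invariant as we wish.*

This is due to Matui [Ma2] for $\mathbb Z^d$ and to Kerr–Naryshkin [KN] for elementary amenable groups. These cases suffice for both corollaries. The general case is due to Glasner–Liu [GL], combined with [KS] and [Ke].

We call such a partition a *castle*, with *towers* $(V_j,F_j)$ and *levels* $gV_j$. By subdividing the $V_j$, we can make the levels refine any given clopen partition.

**Lemma 2.1.** *Let $Z$ be a free system, $U\subset Z$ clopen and $a\in H_0(Z)$.*

*(a) If $\lambda(a)>0$ for all $\lambda\in\operatorname{Pr}(Z)$, then $a\in H_0(Z)^+$. If also $\lambda(a)<\lambda(U)$ for all $\lambda$, then $a=[V]$ for some clopen $V\subset U$.*

*(b) Given a finite probability vector $(p_i)$ and $\varepsilon>0$, there is a clopen partition $U=\bigsqcup U_i$ with $|\lambda(U_i)-p_i\lambda(U)|<\varepsilon$ for all $\lambda$. Hence $H_0(Z)$ has dense image in $\operatorname{Aff}(\operatorname{Pr}(Z))$.*

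*(c) For finite $W\ne\emptyset$, the set $U$ is a finite disjoint union of $W$-separated clopen sets. It contains a $W$-separated clopen set $U'$ with $\lambda(U')\ge\lambda(U)/|W|^2$ for all $\lambda$.*

*Proof.* (a) Let $a=[f]$. For sufficiently invariant $F$ and all $z$, we have $\sum_{g\in F}f(gz)>0$, since otherwise a limit of empirical measures contradicts the hypothesis. In the second case this sum is likewise less than $\sum_{g\in F}1_U(gz)$.

Take a castle with $f$ and $1_U$ constant on levels. Then $a=\sum n_j[V_j]$, where $n_j>0$ is the sum of $f$ along the $j$-th tower. In the second case, select $n_j$ levels of that tower inside $U$.

(b) In each tower, distribute the levels contained in $U$ in the proportions $p_i$, up to one level. The error is at most $1/\min_j|F_j|$. Density follows because the functions $\lambda\mapsto\lambda(U)$ span a dense subspace.

(c) The partition $U=\bigsqcup U_i$ exists by freeness and compactness. Put $U_i'=U_i\setminus W^{-1}W\bigcup_{j<i}U_j'$ and $U'=\bigcup U'_i$. Then $U'$ is $W$-separated and $U\subset W^{-1}WU'$. ∎

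For a minimal action, every invariant measure has full support. So (a) and (b) prove necessity in Theorem A.

Now fix an admissible triple $(G,G^+,u)$ and its simplex $K$. Recall that $\operatorname{Aff}(K)$ has the Riesz decomposition property.

**Lemma 2.2.** *(a) If $0<v<\sum_{i=1}^n w_i$ in $G$ and all $w_i>0$, then $v=\sum v_i$ with $0<v_i<w_i$.*

*(b) Let $O$ be an open convex subset of a finite-dimensional affine space, and let $\Phi:K\to O$ be continuous and affine. Then $\Phi=\sum_j e_j\sigma_j$ for finitely many points $\sigma_j\in O$ and functions $e_j\in\operatorname{Aff}(K)$ with $e_j\ge0$ and $\sum e_j=1$.*

*Proof.* (a) Put $w=\sum w_i$ and choose $t>0$ with $t\hat w\le\hat v\le(1-t)\hat w$. Riesz decomposition of $\hat v-t\hat w$ gives $\hat v=\sum e_i$ with $t\hat w_i\le e_i\le(1-t)\hat w_i$. For $i<n$ choose $v_i$ with $\hat v_i$ close to $e_i$, and let $v_n$ be the remainder.

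(b) Choose a polytope $\Pi$ with $\Phi(K)\subset\Pi\subset O$. Barycentric coordinates in a large simplex give a representation of the required form, except that the $\sigma_j$ may lie outside $\Pi$.

Let $l\ge0$ be one of the affine inequalities defining $\Pi$, and put $l_j=l(\sigma_j)$. Then $\sum_{l_j<0}|l_j|e_j\le\sum_{l_i>0}l_ie_i$. Riesz decomposition gives $h_{ij}\ge0$ with $\sum_ih_{ij}=|l_j|e_j$ and $\sum_jh_{ij}\le l_ie_i$.

Move weight $h_{ij}/l_i$ from $\sigma_i$, and weight $h_{ij}/|l_j|$ from $\sigma_j$, to the zero of $l$ on the segment $[\sigma_i,\sigma_j]$. This represents $\Phi$ by points that satisfy $l\ge0$ and lie in the convex hull of the old points. Repeat for each defining inequality. ∎

## 3. Flexible subshifts

Subshifts have finite alphabets and carry the action $(gx)(g')=x(g'g)$. A *window* is a finite symmetric set $S\ni e$. It is a window *for a function* $f$ if $f(x)$ depends only on $x|_S$. It is a window *for a subshift of finite type* $N$ if $N$ is defined by a set of allowed patterns on $S$.

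Write $x\sim y$ if $x$ and $y$ differ at finitely many sites. Such a pair in $N$ is a **move**. It defines a homomorphism
$$\delta_{x,y}:H_0(N)\to\mathbb Z,\qquad \delta_{x,y}[f]=\sum_{g\in\Gamma}\big(f(gy)-f(gx)\big).$$
A class is **$m$-null** if every $\delta_{x,y}$ sends it into $m\mathbb Z$. It is **null** if every $\delta_{x,y}$ kills it.

Translating a finite set out of a window gives the following observation.

**(O)** A locally constant function that is invariant under an infinite subgroup is constant on $\sim$-classes.

**Definition.** A nonempty subshift of finite type $N$ is **flexible** if it has these two properties.

- **(F1)** Every $\sim$-class is dense in $N$.
- **(F2)** For every $\varepsilon>0$ and every sufficiently invariant finite $F$, there is $D\subset\Gamma$ with $|D|\le\varepsilon|F|$ such that, for all $x,y\in N$, some $z\in N$ agrees with $y$ on $F\setminus D$ and with $x$ outside $F\cup D$.

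A **step** over a flexible $N$ is a flexible subshift $N'\subset N\times(\text{a full shift})$ that projects onto $N$ and has these two properties.

- **(S1)** Moves lift: if $x'\in N'$ lies over $x$ and $y\sim x$ in $N$, then some $y'\sim x'$ in $N'$ lies over $y$.
- **(S2)** The map $H_k(N)\to H_k(N')$ is injective for $k=0$ and bijective for $k\ge1$.

A move in $N'$ is *vertical* if its two points lie over the same point of $N$. Let $\mathcal N(N'/N)$ be the group of classes in $H_0(N')$ killed by all vertical moves. It contains $H_0(N)$.

For $\gamma\ne e$, put
$$Y_\gamma=\{y\in\{1,2,3\}^\Gamma: y(g)\ne y(\gamma g)\text{ for all }g\}\times\{0,1\}^\Gamma .$$
The element $\gamma$ has no fixed point in $Y_\gamma$.

**Proposition 3.1.** *If $N$ is flexible, then $N'=N\times Y_\gamma$ is a step over $N$, and $\mathcal N(N'/N)=H_0(N)$.*

*Proof.* Every partial proper 3-colouring of a graph of degree two extends. So $Y_\gamma$ is flexible, with $D$ the set of $g\in F$ such that $\gamma g\notin F$ or $\gamma^{-1}g\notin F$. Hence $N'$ is flexible, and (S1) is clear.

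Call the cosets $\langle\gamma\rangle g$ *lines*. Then $Y_\gamma$ is a product, over the lines, of copies of a mixing $\mathbb Z$-subshift of finite type $Y$. Let $\sigma:C(Y,\mathbb Z)\to\mathbb Z$ be the sum over an orbit of length 3 minus the sum over an orbit of length 2. It is shift invariant and $\sigma(1)=1$. Hence
$$C(N',\mathbb Z)=\bigoplus_PC_P,\qquad C_P=C(N,\mathbb Z)\otimes(\ker\sigma)^{\otimes P},$$
where $P$ runs over the finite sets of lines. The group $\Gamma$ permutes the summands.

For $P\neq\emptyset$, the stabilizer $\Gamma_P$ is torsion-free and virtually cyclic, so it is trivial or infinite cyclic. In the second case $H_1(\Gamma_P;C_P)=C_P^{\Gamma_P}$. This group is zero, because by (O) and (F1) its elements depend only on the $N$-coordinate. Shapiro's lemma now gives (S2).

Let $[h]\in\mathcal N(N'/N)$. Modulo coboundaries and $C(N,\mathbb Z)$, write $h=\sum_Qh_Q$, with $h_Q\in C_Q$ and the $Q$ nonempty and in distinct orbits. Let $P$ be one of them of least cardinality. By induction on the number of terms, it suffices to prove that $[h_P]\in H_0(N)$.

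Fix $x\in N$ and $y\sim y'$ in $Y^P$. Extend $y$ and $y'$ by a common configuration $w$ on the other lines. The resulting vertical move kills $[h]$. This is an identity with a fixed finite set of terms, each locally constant in $w$.

Apply $\sigma$ on every line outside $P$. This kills the term coming from $h_Q\circ g$ unless $Qg\subset P$. By minimality, that inclusion forces $Q=P$ and $g\in\Gamma_P$. Therefore
$$\sum_{g\in\Gamma_P}\big(h_P(gx,gy')-h_P(gx,gy)\big)=0.\tag{1}$$
If $\Gamma_P$ is trivial, then $h_P$ is independent of $y$, so it is zero.

Otherwise $\Gamma_P=\langle t\rangle$. A power of $t$ acts by a nonzero translation on each line of $P$, so $(Y^P,t)$ is a mixing subshift of finite type. Recode it as the edge shift of a primitive graph, so that $h_P(x,y)=h_P(x,y_0)$. Choose $n_0$ such that any two vertices are joined by paths of every length $n\ge n_0$. By (1), the sum
$$s_n(x;a,b)=\sum_{i<n}h_P(t^ix,y_i)$$
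does not depend on the path $y_0\cdots y_{n-1}$ from $a$ to $b$.

Fix a vertex $o$ and put $\varphi(x,a)=s_{2n_0}(x;a,o)$. Using paths that visit $o$ at time $n_0$, we see that $s_{2n_0+1}(x;a,o)-\varphi(x,a)$ is a function $q(x)$ of $x$ alone. For an edge $y_0$ from $a$ to $a'$, it follows that
$$h_P(x,y_0)=q(x)+\varphi(x,a)-\varphi(tx,a').$$
Thus $[h_P]=[q]\in H_0(N)$. ∎

## 4. Adjoining a root

**Proposition 4.1.** *Let $N$ be flexible, $p$ a prime, and $[f]\in H_0(N)$ a $p$-null class. There are a step $N'$ over $N$ and a class $b\in H_0(N')\setminus H_0(N)$ such that*
$$pb=[f],\qquad \mathcal N(N'/N)=H_0(N)+\mathbb Zb .$$

The case $f=0$ creates torsion. The proof occupies this section.

Choose a window $S$ for $N$ and $f$ that generates a non-cyclic subgroup $\Lambda$. Give $\Gamma$ the edges $g\to sg$, $s\in S$. The components of this graph are the cosets $\Lambda g$.

A finitely generated torsion-free group with more than one end is cyclic or a nontrivial free product [St]. Since $\Lambda$ is amenable, it has one end. A group of linear growth is virtually cyclic [Ju], so $\sup_r|S^r|/r=\infty$.

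A *flow* is an element $\theta$ of $\Theta=(\mathbb F_p^S)^\Gamma$, with $\theta_s(g)$ its value on the edge $g\to sg$. Put
$$\operatorname{div}\theta(g)=\sum_{s\in S}\big(\theta_s(g)-\theta_s(s^{-1}g)\big).$$
A finitely supported function with sum zero on a connected set is the divergence of a finitely supported flow inside that set. The map $\operatorname{div}:\Theta\to\mathbb F_p^\Gamma$ is onto: its image is closed, and flows along rays give the point masses. Let $L$ be its kernel, a compact group, and let $L_0\subset L$ be the subgroup of finitely supported elements.

On $Z=N\times\Theta$ define the *charge* $c:Z\to\mathbb F_p^\Gamma$ by
$$c(x,\theta)(g)=f(gx)-\operatorname{div}\theta(g),$$
and put $N'=c^{-1}(0)$. This is a subshift of finite type. It projects onto $N$, and $L$ acts simply transitively on each fibre.

Use tildes for lifts from $\mathbb F_p$ to $\{0,\dots,p-1\}$, and let $\tilde c(z)$ be the lift of $c(z)(e)$. The function $d=\sum_s(\tilde\theta_s(e)-\tilde\theta_s(s^{-1}))$ is an integer coboundary. There is $f'\in C(Z,\mathbb Z)$ with
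$$f-d=pf'+\tilde c.\tag{2}$$
Put $b=[f'|_{N'}]$. Then $pb=[f]$.

### 4.1. Three combinatorial facts

**(i)** *If $x,y\in N$ agree outside a finite set $T$, then $\sum_{g\in\Omega}(f(gy)-f(gx))\equiv0\pmod p$ for every component $\Omega$ of $ST$.*

Let $y'$ equal $y$ on $T\cap\Omega$ and $x$ elsewhere. On $Sg$, it agrees with $y$ if $g\in\Omega$ and with $x$ otherwise. So $y'\in N$, and the sum equals $\delta_{x,y'}[f]$.

**(ii)** *For every finite $F$ there is a finite $F^*\supset F$ such that any flow with zero divergence on $F^*$ agrees on $F$ with an element of $L_0$. In particular, $L_0$ is dense in $L$.*

Let $F^*$ be the union of $F$ and the finite components of its complement. Restrict the flow to the edges that meet $F^*$. The divergence of this restriction vanishes on $F^*$ and has sum zero on every coset. By one-endedness, each set $\Lambda g\setminus F^*$ is connected. So the divergence can be cancelled by a finitely supported flow outside $F^*$.

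**(iii)** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Let $\Omega$ be finite and connected, and let $B\subset\Omega$ contain $\partial\Omega=\{g\in\Omega:Sg\not\subset\Omega\}$. Then $B$ lies in a connected subset of $\Gamma$ of size at most $\varepsilon|\Omega|+C_\varepsilon|B|$.*

Choose $r$ with $4r+1\le\varepsilon|S^r|$. Let $J\subset\Omega$ be a maximal set with pairwise distances greater than $2r$. The $r$-balls about its points are disjoint and lie in $\Omega\cup S^r\partial\Omega$. Hence $|J|\le|\Omega|/|S^r|+|B|$.

Every point of $\Omega$ is within $2r$ of $J$, and $\Omega$ is connected. So $J$ can be connected by $|J|-1$ paths of length at most $4r+1$. Join each point of $B$ to $J$ by a path of length at most $2r$. This proves (iii) with $C_\varepsilon=6r+1$.

### 4.2. Moves lift, and $N'$ is flexible

Let $(x,\theta)\in N'$ and $y\sim x$. By (i), the charge of $(y,\theta)$ can be cancelled by a finitely supported flow. This is (S1).

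For (F1), let $(x,\theta),(y,\eta)\in N'$ and let $F$ be finite. Choose $z\sim x$ agreeing with $y$ on $SF^*$, and lift it to $(z,\zeta)\sim(x,\theta)$. Then $\eta-\zeta$ has zero divergence on $F^*$. By (ii), adding an element of $L_0$ makes $\zeta$ agree with $\eta$ on $F$.

For (F2), let $F$ be very invariant and let $D$ be given by (F2) for $N$. Put
$$T=F\cup D,\qquad B=SD\cup\big(SF\cap S(\Gamma\setminus F)\big).$$
We can make $|B|/|F|$ arbitrarily small. If $g\in ST\setminus B$, then $Sg\subset F\setminus D$. Thus $ST\subset F\cup B$, and $\partial\Omega\subset B$ for every component $\Omega$ of $ST$.

Apply (iii) to each pair $(\Omega,B\cap\Omega)$, and let $D'\supset B\supset D$ be the union of the resulting sets. For sufficiently invariant $F$,
$$|D'|\le\varepsilon|ST|+C_\varepsilon|B|\le2\varepsilon|F|.$$

Given $(x,\theta),(y,\eta)\in N'$, take $z$ from (F2) for $N$. Let $\zeta$ equal $\eta$ on $F$ and $\theta$ elsewhere. The charge of $(z,\zeta)$ is supported in $B$, and its value at $g$ is
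$$f(gz)-f(gx)-\operatorname{div}(\zeta-\theta)(g).$$
Its sum over each $\Omega$ is zero, by (i) and because every edge in the support of $\zeta-\theta$ lies in $ST$. So it can be cancelled by a flow inside $D'$. This proves (F2).

### 4.3. Homology away from $p$

For a $\Gamma$-module, we omit $\Gamma$ from the notation for homology. Call a module *induced* if it is a direct sum of subgroups that $\Gamma$ permutes freely. Induced modules have no homology in positive degrees.

Put
$$I=\{k\in C(Z,\mathbb Z):k|_{N'}=0\},\qquad E=\frac{C(Z,\mathbb Z)}{C(N,\mathbb Z)},\qquad Q=\frac{C(N',\mathbb Z)}{C(N,\mathbb Z)}.$$
Then $0\to I\to E\to Q\to0$ is exact, and all three groups are torsion-free.

Consider a full shift with a symbol $0$. For a finitely supported configuration $a$, let $m_a$ be the indicator function of the configurations that agree with $a$ on $\operatorname{supp}a$. The $m_a$ form a basis of the continuous integer-valued functions. Since $\Gamma$ is torsion-free, it permutes those with $a\ne0$ freely. Applying this to $\Theta$ shows that $E$ is induced and $H_0(E)$ is torsion-free.

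**Claim 1.** *We have $H_k(Q[1/p])=0$ for $k\ge1$. Every class in $\mathcal N(N'/N)$ maps to zero in $H_0(Q[1/p])$.*

*Proof.* We may extend scalars to the domain $R=\mathbb Z[1/p,e^{2\pi i/p}]$, which is free over $\mathbb Z[1/p]$. Decomposing under the action of $L$ gives
$$Q\otimes R=\bigoplus_{1\ne\chi\in\hat L}C_\chi,\qquad C_\chi=\{h\in C(N',R):h(z+\ell)=\chi(\ell)h(z)\}.$$
For $\ell\in L_0$, we have $\chi(g\ell)=1$ for all but finitely many $g$. A character with infinite stabilizer is therefore trivial on $L_0$, and so is trivial by (ii). Hence $\Gamma$ permutes the summands freely, which proves the first assertion.

Represent the image of a class in $\mathcal N(N'/N)$ by $\sum h_\chi$, with the $\chi\neq1$ in distinct orbits. For $\ell\in L_0$, the vertical moves $(z,z+\ell)$ give
$$\sum_{\chi,g}(\chi(g\ell)-1)\,h_\chi\circ g=0.$$
The terms lie in distinct summands, so $(\chi(\ell)-1)h_\chi=0$. By (ii) we can choose $\ell$ with $\chi(\ell)\ne1$. Thus $h_\chi=0$. ∎

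### 4.4. Homology at $p$

Let $A=\mathbb Z[1/p]/\mathbb Z$. An element $k\in I\otimes A$ is a locally constant function $Z\to A$ that vanishes on $N'$. By compactness, there is a finite $T$ such that $k(z)=0$ whenever $c(z)|_T=0$. So, when $c(z)$ has finite support, the *orbit sum*
$$\bar k(z)=\sum_{g\in\Gamma}k(gz)$$
involves only $g\in T^{-1}\operatorname{supp}c(z)$. It depends only on the class of $k$ in $H_0(I\otimes A)$.

**Claim 2.** *The module $I\otimes A$ has no homology in positive degrees. If $\bar k=0$, then $[k]=0$ in $H_0(I\otimes A)$.*

*Proof.* The surjection of profinite groups $\operatorname{div}$ has a continuous section. This gives coordinates $(c,x,\ell)\in\mathbb F_p^\Gamma\times N\times L$ on $Z$, in which
$$g(c,x,\ell)=(gc,\,gx,\,g\ell+\beta_g(c,x))$$
with $\beta_g$ continuous. As an abelian group,
$$I\otimes A=\bigoplus_{a\ne0}m_a\otimes C(N\times L,A),$$
where $a$ runs over the finitely supported charges.

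Let $B_j\subset C(N\times L,A)$ consist of the functions killed by every product of $j$ difference operators $w\mapsto w(\cdot,\cdot+\ell)-w$, with $B_0=0$. The $B_j$ exhaust $C(N\times L,A)$. Indeed, each function takes values in a finite cyclic $p$-group and is invariant under an open subgroup of $L$, and the augmentation ideal of a finite $p$-group over $\mathbb Z/p^n$ is nilpotent.

Put $I_j=\bigoplus_{a\neq 0} m_a\otimes B_j$. Modulo any open subgroup of $L$, the map $\beta_g$ is locally constant. So translation by $\beta_g$ preserves $I_j$ and acts trivially on $I_j/I_{j-1}$. It follows that $I_j$ is a submodule and that $\Gamma$ acts diagonally on
$$I_j/I_{j-1}=\bigoplus_{a\neq0} m_a\otimes(B_j/B_{j-1}).$$
These quotients are induced, which proves the first assertion.

Suppose $k\in I_j$ and $\bar k=0$. Modulo coboundaries from $I_j$, and modulo $I_{j-1}$, write $k=\sum m_a\otimes w_a$, with the $a$ in distinct orbits and $w_a\notin B_{j-1}$.

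If this sum is nonempty, choose in it an $a$ whose support has least cardinality. For $a'$ in the sum, $m_{a'}(ga)=1$ forces $a'=ga$, and hence $a'=a$ and $g=e$. So $\bar k(a,\cdot,\cdot)\equiv w_a$ modulo $B_{j-1}$, a contradiction. Thus $k$ is cohomologous to an element of $I_{j-1}$. Induction on $j$ finishes the proof. ∎

**Claim 3.** *The kernel of $H_0(I\otimes A)\to H_0(E\otimes A)$ has order $p$ and is generated by $[\tilde c/p]$.*

*Proof.* By (2), the class $[\tilde c/p]$ lies in the kernel. It has order $p$, since its orbit sum at a single unit charge is $1/p$.

Let $[k]$ lie in the kernel. Then $k$ is a function of $x$ plus a coboundary in $C(Z,A)$. So $\bar k(x,\theta)$ is unchanged when $\theta$ is modified at finitely many sites. On the set of points with a given finitely supported charge $a$, the function $\bar k$ is locally constant and $L_0$-invariant, and hence $L$-invariant. We may therefore write it as $\bar k(x,a)$.

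This function satisfies $\bar k(gx,ga)=\bar k(x,a)$. It depends on $a$ only through the sums of $a$ over the cosets $\Lambda g$. In particular, $x\mapsto\bar k(x,1_e)$ is $\Lambda$-invariant. By (O) and (F1), it is a constant $\kappa$.

With $T$ as above, put $k^*=\sum_{g\in T^{-1}}k\circ g$. This locally constant function equals $\kappa$ where $c=1_e$. By compactness, it equals $\kappa$ wherever $c$ agrees with $1_e$ on some fixed finite set $T'$.

Suppose that $c(z)=\sum_{i=1}^n1_{g_i}$, with $g_ig_j^{-1}\notin T'\cup TT^{-1}$ for $i\ne j$. Then
$$\bar k(z)=\sum_ik^*(g_iz)=n\kappa.$$
The cosets are infinite, so any $n$ unit charges can be moved into such a position within their cosets. The formula $\bar k(z)=n\kappa$ therefore holds for arbitrary $g_1,\dots,g_n$, with repetitions allowed.

Taking $p$ equal points gives $p\kappa=0$. Moreover, $k-\kappa\tilde c$ has zero orbit sum. By Claim 2, $[k]=[\kappa\tilde c]$, which is a multiple of $[\tilde c/p]$. ∎

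### 4.5. End of the proof

By Claim 2, and because $E\otimes A$ is induced, $H_k(Q\otimes A)=0$ for $k\ge2$. Claim 1 and the exact sequence $0\to Q\to Q[1/p]\to Q\otimes A\to0$ then give $H_k(Q)=0$ for $k\ge1$. This proves (S2), and $H_0(Q)=H_0(N')/H_0(N)$.

Apply the snake lemma to
$$\begin{array}{ccccccccc}
&&H_0(I)&\to&H_0(I[1/p])&\to&H_0(I\otimes A)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H_0(E)&\to&H_0(E[1/p])&\to&H_0(E\otimes A).
\end{array}$$
The middle vertical map is injective by Claim 1. So the connecting map identifies the group in Claim 3 with the kernel of $H_0(Q)\to H_0(Q[1/p])$. By (2), it sends $[\tilde c/p]$ to the image of $-b$.

Thus $b\notin H_0(N)$, and Claim 1 gives $\mathcal N(N'/N)\subset H_0(N)+\mathbb Zb$. The reverse inclusion holds because $pb\in H_0(N)$. Proposition 4.1 is proved. ∎

## 5. A free system with a $G$-valued measure

### 5.1. The system

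Consider a sequence of steps $M_0\leftarrow M_1\leftarrow\cdots$, with $M_0$ a point. Put $M=\varprojlim M_n$ and $H=H_0(M)=\bigcup_n H_0(M_n)$.

A *move in $M$* is a pair that projects to a move in every $M_n$. Let $\Delta\subset\operatorname{Hom}(H,\mathbb Z)$ be the group generated by the corresponding homomorphisms. By (S1), a class in $H_0(M_n)$ is null, or $m$-null, for $M_n$ if and only if it is so for $M$.

**Proposition 5.1.** *There are such a sequence and a homomorphism $\nu:H\to G$ with $\nu[1]=u$ and the following properties.*

- **(M1)** *For every $\gamma\ne e$ there is $n$ with $M_{n+1}=M_n\times Y_\gamma$. In particular, $M$ is free.*
- **(M2)** *If $a\in H$ is null, then $ma\in\mathbb Z[1]$ for some $m\ge1$. If also $\nu(a)=0$, then $a=0$.*
- **(M3)** *If $m\ge1$, $a\in H$ is $m$-null and $\nu(a)=mv$, then $a=mb$ for some $b\in H$ with $\nu(b)=v$.*

*Proof.* We construct $M_n$ and $\nu|_{H_0(M_n)}$ inductively, keeping (M2). It holds for $H_0(M_0)=\mathbb Z$.

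A *task* is a triple $(a,p,v)$, where $p$ is prime, $a$ is a $p$-null class already constructed, and $\nu(a)=pv$. A *solution* is a class $b$ with $pb=a$ and $\nu(b)=v$. Tasks and solutions persist under later steps. By a diagonal enumeration, we attend to every task that arises and to every $\gamma\ne e$.

For $\gamma$, apply Proposition 3.1. For a task with no solution in $H_0(M_n)$, apply Proposition 4.1 and set $\nu(b)=v$. This is consistent because $b$ has order exactly $p$ modulo $H_0(M_n)$. Tasks that already have a solution are skipped.

After either kind of step, $\nu$ is defined on $\mathcal N=\mathcal N(M_{n+1}/M_n)$. The countable group $H_0(M_{n+1})/\mathcal N$ embeds in a product of copies of $\mathbb Z$, so it is free by Specker's theorem [Sp]. Hence $\nu$ extends to $H_0(M_{n+1})$.

To check (M2), let $t\in H_0(M_{n+1})$ be null. Then $t\in\mathcal N$. If $t\in H_0(M_n)$, use (S1) and induction. Otherwise the step came from a task, and $pt$ is a null class of $M_n$. This gives the first assertion.

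Suppose in this case that $\nu(t)=0$. Then $pt=0$ by induction. Some multiple $t'$ of $t$ satisfies $b-t'\in H_0(M_n)$. So $b-t'$ was already a solution, a contradiction.

This proves (M3) for primes. For $m=pm'$, first write $a=pa'$ with $\nu(a')=m'v$. The class $a'$ is $m'$-null, so induction on $m$ applies. ∎

Fix $M$ and $\nu$. All partitions below are finite and clopen. A partition $\mathcal P$ of some $M_n$ is understood to have nonempty atoms, and is identified with its pullback to $M$.

For a homomorphism $\rho$ defined on $H$, write $\rho(\mathcal P)=(\rho[P])_{P\in\mathcal P}$. Put
$$\Delta_{\mathcal P}=\{\delta(\mathcal P):\delta\in\Delta\}\subset\mathbb Z^{\mathcal P},\qquad \Sigma_{\mathcal P}=\{\lambda(\mathcal P):\lambda\in\operatorname{Pr}(M)\}\subset\mathbb R^{\mathcal P}.$$
Let $\mathcal A_{\mathcal P}$ be the affine hull of $\Sigma_{\mathcal P}$, and let $\Sigma^\circ_{\mathcal P}$ be its relative interior.

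### 5.2. Surgery

Let $N=M_n$, let $\pi:M\to N$ be the projection, and let $\mathcal P$ be a partition of $N$. For a map $\psi:M\to N$, put
$$[\psi]=([\psi^{-1}P])_{P\in\mathcal P}\in H^{\mathcal P}.$$
The map $\psi$ is determined by its *colouring* $z\mapsto\psi(z)(e)$, since $\psi(z)(g)$ is the colour of $gz$.

**Lemma 5.2.** *Let $S$ be a window for $N$ and $\mathcal P$. Let $x,y\in N$ agree outside a finite set $T$, and let $W\supset S^2T$ be finite. Let $V\subset M$ be clopen and $W$-separated, with $\psi(z)|_W=x|_W$ for all $z\in V$.*

*Recolour $gV$ with $y(g)$ for each $g\in T$. The result is a map $\psi':M\to N$ with $\psi'(z)|_W=y|_W$ for $z\in V$, and*
$$[\psi']=[\psi]+\delta_{x,y}(\mathcal P)\,[V].$$

*Proof.* The assertion about $z\in V$ follows from separation. If $z\notin STV$, then $\psi'(z)|_S=\psi(z)|_S$. If $z\in gV$ with $g\in ST$, then the pattern on $S$ changes from $(gx)|_S$ to $(gy)|_S$. So $\psi'$ takes values in $N$, and
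$$1_P\circ\psi'-1_P\circ\psi=\sum_{g\in ST}\big(1_P(gy)-1_P(gx)\big)1_{gV}.\qquad∎$$

**Lemma 5.3.** *The space $\mathcal A_{\mathcal P}$ is a coset of $\mathbb R\Delta_{\mathcal P}$. It contains $\rho(\mathcal P)$ for every homomorphism $\rho:H\to\mathbb R$ with $\rho[1]=1$. Every point of $\Sigma^\circ_{\mathcal P}$ comes from an invariant measure of full support.*

*Proof.* Let $Q\subset N$ be nonempty and clopen. Choose $\lambda\in\operatorname{Pr}(M)$ and $z\in\operatorname{supp}\lambda$. By (F1), there is $y\in Q$ with $y\sim\pi(z)$. Apply surgery to $\pi$, with $W$ large and $V$ a small neighbourhood of $z$. Then $\psi'(V)\subset Q$, so the invariant measure $\psi'_*\lambda$ charges $Q$. Lift it to $M$. A countable convex combination of these lifts, over all $n$ and $Q$, is a measure $\lambda_0\in\operatorname{Pr}(M)$ of full support.

Every point of $\Sigma_{\mathcal P}^\circ$ comes from a measure $t\lambda_0+(1-t)\lambda$ with $t>0$. This proves the last assertion.

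If $f\in\mathbb Z^{\mathcal P}$ is orthogonal to $\Delta_{\mathcal P}$, then $[f]$ is null. By (M2), $\rho[f]$ does not depend on $\rho$. So all the vectors $\rho(\mathcal P)$ lie in one coset of $\mathbb R\Delta_{\mathcal P}$.

Finally, let $(x,y)$ be a move in $N$. Surgery on a small neighbourhood $V$ of a lift of $x$ shows that $\lambda_0(\mathcal P)+\lambda_0(V)\delta_{x,y}(\mathcal P)\in\Sigma_{\mathcal P}$. Hence $\mathcal A_{\mathcal P}$ is the whole coset. ∎

### 5.3. Making the measure positive

**Proposition 5.4.** *There is a homomorphism $\mu:H\to G$ with $\mu[1]=u$ and the following properties.*

*(a) We have $\mu[U]>0$ for every nonempty clopen $U$. For $\tau\in K$, the invariant measure $\lambda_\tau(U)=\widehat{\mu[U]}(\tau)$ satisfies $\lambda_\tau(\mathcal P)\in\Sigma_{\mathcal P}^\circ$ for every $\mathcal P$.*

*(b) If $0<v<\mu[U]$, then $v=\mu[V]$ for some clopen $V\subset U$.*

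*(c) Let $\mu(a)=0$. If $a$ is null, then $a=0$. If $a$ is $m$-null with $m\geq1$, then $a\in m\ker\mu$.*

*(d) If $\|\hat v\|<\eta<1/4$, then $v=\mu(a)$ for some $a\in H$ with $\|a\|\le4\eta$.*

*Proof.* Consider pairs $(\mathcal P,\rho)$, where
$$\rho=\nu+\sum_i\delta_i(\cdot)\,v_i\tag{3}$$
is a finite sum with $\delta_i\in\Delta$ and $v_i\in G$. Call the pair *interior* if the affine map $\hat\rho(\mathcal P):K\to\mathbb R^{\mathcal P}$ takes values in $\Sigma_{\mathcal P}^\circ$. In that case $\rho[P]>0$ for all $P\in\mathcal P$, by Lemma 5.3. The pair $(\{M\},\nu)$ is interior.

We give two ways of passing to an interior pair with a finer partition, without changing $\rho(\mathcal P)$.

*Refining.* Let $\mathcal P'$ refine $\mathcal P$, and let $r:\mathbb R^{\mathcal P'}\to\mathbb R^{\mathcal P}$ be the summation map. It maps $\Sigma_{\mathcal P'}$ onto $\Sigma_{\mathcal P}$, and so maps relative interior onto relative interior.

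By Lemma 2.2(b), write $\hat\rho(\mathcal P)=\sum e_j\sigma_j$ with $\sigma_j\in\Sigma^\circ_{\mathcal P}$. Lift each $\sigma_j$ to $\sigma_j'\in\Sigma_{\mathcal P'}^\circ$. By Lemma 5.3, the map $\sum e_j\sigma_j'-\hat\rho(\mathcal P')$ takes values in
$$\mathbb R\Delta_{\mathcal P'}\cap\ker r=\mathbb R(\Delta_{\mathcal P'}\cap\ker r).$$
So it equals $\sum\xi_i\,\delta_i(\mathcal P')$, with $\xi_i\in\operatorname{Aff}(K)$, $\delta_i\in\Delta$ and $\delta_i(\mathcal P)=0$. Choose $v_i\in G$ with $\hat v_i$ sufficiently close to $\xi_i$. Then $(\mathcal P',\rho+\sum\delta_i(\cdot)v_i)$ is interior.

*Splitting.* Let $P\in\mathcal P$ and $0<v<\rho[P]$. Choose $n$ such that $\mathcal P$ comes from $M_n$ and $M_{n+1}=M_n\times Y_\gamma$ for some $\gamma$. Split $P=P_0\sqcup P_1$ according to the value at $e$ of the $\{0,1\}^\Gamma$-coordinate of $Y_\gamma$. Call the new partition $\mathcal P'$.

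Flipping this bit at a point of $P_0$ gives $\delta\in\Delta$ with $\delta(\mathcal P)=0$ and $\delta[P_1]=1$. Then $\rho'=\rho+\delta(\cdot)(v-\rho[P_1])$ satisfies $\rho'[P_1]=v$. Products with Bernoulli measures show that
$$\Sigma_{\mathcal P'}\cong\{(s,t):s\in\Sigma_{\mathcal P},\ 0\le t\le s_P\},$$
where $t$ is the mass of $P_1$. So $(\mathcal P',\rho')$ is interior.

Now enumerate the pairs $(U,v)$ with $U$ clopen and $v\in G$. For each in turn, first refine so that $U$ is a union of atoms. If $0<v<\rho[U]$, distribute $v$ among these atoms by Lemma 2.2(a), and split them accordingly.

The resulting homomorphisms are eventually constant on each class. Their limit $\mu$ satisfies (a) and (b). On each finitely generated subgroup, it agrees with a homomorphism of the form (3).

(c) By (3), $\mu=\nu$ on null classes, so the first assertion follows from (M2). If $a$ is $m$-null and $\mu(a)=0$, then (3) gives $\nu(a)\in mG$. By (M3), $a=mb$ for some $b$, and then $m\mu(b)=0$. Apply (M3) to the zero class to find $t$ with $mt=0$ and $\nu(t)=\mu(b)$. Torsion classes are null, so $\mu(t)=\mu(b)$. Hence $a=m(b-t)\in m\ker\mu$.

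(d) By Lemma 2.1(b), choose clopen sets $U',U$ with $\eta<\lambda(U')<2\eta$ and $3\eta<\lambda(U)<4\eta$ for all $\lambda$. Then $0<v+\mu[U']<\mu[U]$. By (b), $v+\mu[U']=\mu[V]$ for some $V\subset U$. Take $a=[V]-[U']$. ∎

## 6. Killing the kernel

We keep $N=M_n$, $\pi$ and $\mathcal P$ as in §5.2. The next lemma, a tower-painting argument of the kind familiar from ergodic theory, realizes prescribed statistics approximately.

**Lemma 6.1.** *Let $(U_j)$ be a partition of $M$, and let $\kappa_j\in\operatorname{Pr}(N)$. Let $\mathcal Q$ be a finite family of clopen subsets of $N$, and let $\varepsilon>0$. There is a map $\psi:M\to N$ with $[\psi]\in[\pi]+\Delta_{\mathcal P}H$ and*
$$\Big|\lambda(\psi^{-1}Q)-\sum_j\lambda(U_j)\kappa_j(Q)\Big|<\varepsilon\qquad(Q\in\mathcal Q,\ \lambda\in\operatorname{Pr}(M)).$$

Here $\Delta_{\mathcal P}H\subset H^{\mathcal P}$ is the subgroup generated by the products $\delta a$ with $\delta\in\Delta_{\mathcal P}$ and $a\in H$.

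*Proof.* Let $S$ be a window for $N$, $\mathcal P$ and $\mathcal Q$, and let $\eta<\varepsilon/(2+|S|)$. Choose a castle in $M$ whose levels refine $(U_j)$. For each tower $(V,F)$, we require that:

- $Sg\subset F$ for at least $(1-\eta)|F|$ elements $g\in F$;
- (F2) holds for $F$ with a set $D$ of size at most $\eta|F|$.

Assign $\kappa_j$ to each level contained in $U_j$, and let $\kappa_V$ be the average of these measures over the tower $(V,F)$. Then
$$\sum_{(V,F)}|F|\,\lambda(V)\,\kappa_V=\sum_j\lambda(U_j)\kappa_j.$$
By Lemma 2.1(b), partition each $V$ into clopen sets $V_w$, indexed by the patterns $w\in N|_F$, so that for all $\lambda$,
$$\sum_{(V,F)}|F|\sum_w\big|\lambda(V_w)-\kappa_V(w)\lambda(V)\big|<\eta.$$

Let $\omega$ be the map from $M$ to the full shift whose colouring is $w(g)$ on $gV_w$. Regard $Q$ as a set of patterns on $S$. Since $\kappa_V$ is invariant, each level $gV$ with $Sg\subset F$ contributes $\lambda(V)\kappa_V(Q)$ to $\lambda(\omega^{-1}Q)$, up to errors that total less than $\eta$. The other levels have total measure at most $\eta$. So $\lambda(\omega^{-1}Q)$ is within $2\eta$ of the required value.

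We now approximate $\omega$ by surgeries, starting from $\pi$. For each tower, put $T=F\cup D$ and $W=S^2T$, and cut each $V_w$ into $W$-separated clopen pieces. Treat these finitely many pieces one at a time.

For a piece $V'\subset V_w$ and the current map $\psi$, divide $V'$ according to the pattern $\psi(z)|_W$. For each part, choose $x\in N$ with that pattern. By (F2), choose $y\in N$ that equals $w$ on $F\setminus D$ and equals $x$ outside $T$. Perform the surgery. Since $V'$ is $W$-separated, this does not affect the patterns on its other parts.

Treating $V'$ installs the colours of $\omega$ on $(F\setminus D)V'$ and changes nothing outside $FV'\cup DV'$. The sets $FV'$ partition $M$. So the final colouring agrees with that of $\omega$ outside $\bigcup DV$, a set of measure at most $\eta$. Hence $|\lambda(\psi^{-1}Q)-\lambda(\omega^{-1}Q)|\le|S|\eta$. The assertion about $[\psi]$ follows from Lemma 5.2. ∎

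We identify $\mathbb Z^{\mathcal P}$ with the integer-valued functions that are constant on atoms.

**Proposition 6.2.** *There is a map $\phi:M\to N$ such that:*

1. *$\mu[\phi^{-1}P]=\mu[P]$ for all $P\in\mathcal P$;*
2. *$[f\circ\phi]=0$ in $H$ whenever $f\in\mathbb Z^{\mathcal P}$ and $\mu[f]=0$;*
3. *every orbit in $M$ meets $\phi^{-1}P$, for every $P\in\mathcal P$.*

*Proof.* We first find the vector $[\phi]\in H^{\mathcal P}$, and then realize it.

**Step 1: an algebraic solution.** Let $R=\{f\in\mathbb Z^{\mathcal P}:\mu[f]=0\}$. Put the scalar product $R\times\Delta_{\mathcal P}\to\mathbb Z$ in Smith normal form. This gives bases $(f_i)$ of $R$ and $(\delta_i)$ of $\Delta_{\mathcal P}$, and an integer $q\ge 0$, such that $f_i\cdot\delta_i=m_i\ge1$ for $i\le q$ and all other products vanish.

The class $[f_i]$ is $m_i$-null for $i\le q$, and null for $i>q$. By Proposition 5.4(c), $[f_i]=m_ia_i$ with $a_i\in\ker\mu$ for $i\le q$, and $[f_i]=0$ for $i>q$.

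Put $\alpha_0=[\pi]-\sum_{i\le q}\delta_ia_i$. For any choice of $a_i\in\ker\mu$, $i>q$, the vector $\alpha=\alpha_0-\sum_{i>q}\delta_ia_i$ satisfies
$$\alpha\in[\pi]+\Delta_{\mathcal P}H,\qquad\mu(\alpha)=\mu(\mathcal P),\qquad f\cdot\alpha=0\quad(f\in R).\tag{4}$$

**Step 2: data independent of $\varepsilon$.** Let $\mathcal A'=\mathcal A_{\mathcal P}\cap R^\perp$. By Lemma 5.3, its direction space has the basis $(\delta_i)_{i>q}$. It contains $\lambda(\alpha_0)$ for every $\lambda\in\operatorname{Pr}(M)$.

By Proposition 5.4(a) and Lemma 2.2(b),
$$\lambda_\tau(\alpha_0)=\lambda_\tau(\mathcal P)=\sum_je_j(\tau)\sigma_j,\qquad\sigma_j\in\mathcal A'\cap\Sigma_{\mathcal P}^\circ .$$
Choose $\kappa_j\in\operatorname{Pr}(N)$ of full support with $\kappa_j(\mathcal P)=\sigma_j$.

Choose a finite list of moves $(x_k,y_k)$ in $N$, closed under reversal, whose vectors $\beta_k=\delta_{x_k,y_k}(\mathcal P)$ generate $\Delta_{\mathcal P}$. Then $\sum_k\beta_k=0$. Choose one set $W\ni e$ that serves for all of them in Lemma 5.2. Put $Q_k=\{x\in N:x|_W=x_k|_W\}$ and $\mathcal Q=\mathcal P\cup\{Q_k\}_k$, and let
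$$\varrho=\min\{\kappa_j(Q):Q\in\mathcal Q,\ j\text{ arbitrary}\}>0.$$

Now let $\varepsilon>0$ be small. Constants in $O(\varepsilon)$ depend only on the data chosen so far. In particular, they are uniform in $\lambda$ and $\tau$.

**Step 3: choosing $\alpha$.** By density, choose $v_j>0$ in $G$ with $\sum v_j=u$ and $\|\hat v_j-e_j\|<\varepsilon$. By Proposition 5.4(b), there is a partition $(U_j)$ of $M$ with $\mu[U_j]=v_j$. Put $\Phi(\lambda)=\sum_j\lambda(U_j)\sigma_j\in\mathcal A'$. Then
$$\lambda(\alpha_0)-\Phi(\lambda)=\sum_{i>q}\xi_i(\lambda)\delta_i,$$
where $\xi_i\in\operatorname{Aff}(\operatorname{Pr}(M))$ and $\xi_i(\lambda_\tau)=O(\varepsilon)$.

By Lemma 2.1(b), choose $b_i\in H$ with $|\lambda(b_i)-\xi_i(\lambda)|<\varepsilon$ for all $\lambda$. Then $\|\widehat{\mu(b_i)}\|=O(\varepsilon)$. By Proposition 5.4(d), there are $b_i'\in H$ with $\mu(b_i')=\mu(b_i)$ and $\|b_i'\|=O(\varepsilon)$.

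Take $a_i=b_i-b_i'$ for $i>q$. The resulting $\alpha$ satisfies (4), and
$$\lambda(\alpha)=\Phi(\lambda)+O(\varepsilon)\qquad(\lambda\in\operatorname{Pr}(M)).\tag{5}$$

**Step 4: realizing $\alpha$ exactly.** Take $\psi$ from Lemma 6.1. Then $\alpha-[\psi]=\sum_i\delta_id_i$ for some $d_i\in H$. By (5), $\lambda(\alpha-[\psi])=O(\varepsilon)$. The $\delta_i$ are linearly independent, so $\|d_i\|=O(\varepsilon)$.

Express the $\delta_i$ as fixed integer combinations of the $\beta_k$. This gives
$$\alpha-[\psi]=\sum_k\beta_kc_k,\qquad c_k\in H,\quad\|c_k\|=O(\varepsilon).$$
Since $\sum\beta_k=0$, we may add the same class to every $c_k$. By Lemma 2.1(b), we may therefore assume that $0<\lambda(c_k)=O(\varepsilon)$ for all $\lambda$.

We now choose clopen sets $V_k$ with $[V_k]=c_k$, one after another. The set
$$\psi^{-1}Q_k\setminus W^{-1}W\bigcup_{l<k}V_l$$
has measure at least $\varrho-O(\varepsilon)\ge\varrho/2$ for every $\lambda$. By Lemma 2.1(c), it contains a $W$-separated clopen set of measure at least $\varrho/(2|W|^2)$ for every $\lambda$. For small $\varepsilon$, Lemma 2.1(a) gives $V_k$ inside that set.

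The sets $gV_k$, for $g\in W$ and all $k$, are pairwise disjoint. So the surgeries along $(x_k,y_k)$ on $V_k$ do not interfere with one another. They produce a map $\phi$ with
$$[\phi]=[\psi]+\sum_k\beta_k[V_k]=\alpha.$$

Properties 1 and 2 follow from (4). By (5), $\lambda(\phi^{-1}P)\ge\varrho-O(\varepsilon)>0$ for every $\lambda$. Every orbit closure carries an invariant measure, and $\phi^{-1}P$ is open. This gives property 3. ∎

## 7. Proofs of the main results

### Proof of Theorem A

Necessity was proved in §2. For the realization, enumerate the strictly positive elements of $G$ as $v_1,v_2,\dots$. By Lemma 2.2(a) and Proposition 5.4(b), each is a finite sum of elements $\mu[V]$ with $V\subset M$ clopen.

We choose $n_1<n_2<\cdots$, partitions $\mathcal P_k$ of $N_k=M_{n_k}$, and maps $\phi_k:N_{k+1}\to N_k$, subject to the following conditions.

- The element $v_k$ is a nonnegative integer combination of the $\mu[P]$, $P\in\mathcal P_k$.
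- The map $\phi_k$ has the three properties of Proposition 6.2 for $\mathcal P_k$.
- The partition $\mathcal P_{k+1}$ refines $\phi_k^{-1}\mathcal P_k$.
- For $j\le k$, the image in $N_j$ of each atom of $\mathcal P_k$ under the maps $\phi_i$ has diameter less than $1/k$, in a fixed metric on $N_j$.

This is possible by induction. Given $N_k$ and $\mathcal P_k$, apply Proposition 6.2. The colouring of the resulting map is locally constant, so the map factors through $M_n$ for all large $n$. Choose $n_{k+1}$ large enough and $\mathcal P_{k+1}$ fine enough.

Let $X=\varprojlim(N_k,\phi_k)$. Then $C(X,\mathbb Z)=\varinjlim C(N_k,\mathbb Z)$, and hence $H_i(X)=\varinjlim H_i(N_k)$ for all $i$.

*The action is free and minimal.* By (M1), each $\gamma\ne e$ has no fixed point in $N_k$ for large $k$. So $X$ is free. The preimages in $X$ of the atoms of the $\mathcal P_k$ form a basis of the topology. By property 3, every orbit meets each of them. So $X$ is minimal. An infinite minimal system has no isolated points, so $X$ is a Cantor set.

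*The ordered group.* Let $f\in C(N_k,\mathbb Z)$, and let $f_l$ be its pullback to $N_l$ under the maps $\phi_i$. For large $l$, the function $f_l$ is constant on the atoms of $\mathcal P_l$. By property 1, $\mu[f_l]$ is then independent of $l$. This eventual value defines a homomorphism
$$\mu_X:H_0(X)\to G,\qquad\mu_X[1]=u.$$
If $\mu[f_l]=0$ for such an $l$, then $[f_{l+1}]=0$ by property 2 and (S2). So $\mu_X$ is injective.

The cone $H_0(X)^+$ is generated by the preimages of the atoms. Their images $\mu[P]$ are positive and generate $G^+$ as a monoid. Thus $\mu_X(H_0(X)^+)=G^+$. Since $G=G^+-G^+$, the map $\mu_X$ is an isomorphism of ordered groups with unit.

*Higher homology.* For $i\ge1$, the constants induce isomorphisms $H_i(\Gamma;\mathbb Z)\to H_i(N_k)$, by (S2). The maps $\phi_k$ preserve the constants, so the same holds for $X$. ∎

### Proof of Corollary B

We may assume $d\ge2$. The ordered coinvariants of a Cantor minimal $\mathbb Z$-system are admissible [HPS]. Theorem A gives a free minimal $\mathbb Z^d$-system with the same ordered coinvariants and unit. The two systems then have the same quotient by the infinitesimals, so they are orbit equivalent by [GMPS, §2]. The description of the range follows from Theorem A. ∎

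### Proof of Corollary C

For a group $\Lambda$, let $\Lambda^\sharp$ be the group of sequences $\mathbb Z\to\Lambda$ that are trivial near $-\infty$ and constant near $+\infty$. Form $\Lambda^\sharp\rtimes\langle t\rangle$, where $t$ is the right shift, and embed $\Lambda$ in it at coordinate $0$.

Let $\iota(g)$ be the sequence equal to $g$ at the nonnegative integers and trivial elsewhere. Then $\iota$ is a homomorphism, and $g=[\iota(g),t]$ for all $g\in\Lambda$.

Iterate this construction starting from $\mathbb Z^2$, and let $\Gamma_0$ be the union. It is countable, torsion-free and locally solvable. The commutator identity says that it is binate, so it is acyclic by Berrick's theorem [Be]. (Acyclic groups are also used to control K-theory in [CHS].)

For $A$ as in the statement, $(K_0(A),K_0(A)^+,[1_A])$ is admissible with $K=T(A)$ [Rø]. Realize it by a $\Gamma_0$-system $X$ as in Theorem A. Then $H_i(X)=0$ for $i\ge1$.

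The algebra $B=C(X)\rtimes\Gamma_0$ is unital, simple, separable and nuclear. It satisfies the UCT [Tu] and is $\mathcal Z$-stable [Ke]. By the Baum–Connes theorem for amenable groups [HK], there is a spectral sequence
$$H_i(\Gamma_0;K_j(C(X)))\Rightarrow K_{i+j}(B);$$
see [PY]. It is concentrated in $i=0$. So the natural map $H_0(X)\to K_0(B)$ is an isomorphism, and $K_1(B)=0$.

By freeness, $T(B)=\operatorname{Pr}(X)$, which is the state space of $H_0(X)\cong K_0(A)$. By admissibility, this state space is $T(A)$. So $A$ and $B$ have the same K-groups, unit class, traces and pairing. The classification theorem (see [CGSTW]) gives $A\cong B$. ∎
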